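\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title{Optimal Liouville theorem for the parabolic Lane--Emden system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nonnegative classical solutions of the parabolic Lane--Emden system
\[
u_t-\Delta u=v^p,\qquad v_t-\Delta v=u^q\qquad\text{in }\R^N\times\R,
\]
where $p,q\geq1$ and $pq>1$. For $N\geq6$ we prove that a nontrivial solution exists if and only if
\[
\frac1{p+1}+\frac1{q+1}\leq\frac{N-2}{N}.
\]
No boundedness, symmetry or decay is assumed. The same holds for $N\leq5$ when $\min\{p,q\}\leq2$. Consequently, below the critical hyperbola all solutions obey universal estimates, and blow-up is of type I. On the hyperbola, these estimates can fail only through the formation of a ground state. The proof rests on a Lyapunov functional for the system, and it extends Quittner's optimal theorem for the scalar heat equation.
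\end{abstract}

\maketitle

\section{Introduction}

This paper concerns nonnegative classical solutions of the parabolic Lane--Emden system
\begin{equation}\label{P}
\begin{cases}
u_t-\Delta u=v^p,\\
v_t-\Delta v=u^q,
\end{cases}
\end{equation}
where $x\in\R^N$, $N\geq1$, $p,q\geq1$ and $pq>1$. The two equations play symmetric roles, so we always take
\[
1\leq p\leq q,\qquad q>1 .
\]
The pair $(p,q)$ is \emph{subcritical} if
\begin{equation}\label{sub}
\frac1{p+1}+\frac1{q+1}>\frac{N-2}{N},
\end{equation}
and \emph{critical} if equality holds. A solution is \emph{entire} if it is defined for all $t\in\R$. Our aim is to show that \eqref{sub} excludes nontrivial entire solutions, whatever their behavior at infinity.

\subsection{Research background}

The steady states of \eqref{P} solve the Lane--Emden system
\begin{equation}\label{E}
-\Delta u=v^p,\qquad -\Delta v=u^q .
\end{equation}
It has positive radial solutions in $\R^N$ whenever \eqref{sub} fails \cite{Lions,SZ}. The Lane--Emden conjecture states that it has no positive solution under \eqref{sub}. After work of many authors, this was known for $N\leq4$ by Souplet's theorem \cite{Souplet}, and it was recently proved in all dimensions by OpenAI \cite{OpenAI}. For critical exponents, Guo, Hu, Peng and Yuan \cite{GHPY} then showed that the ground states are the only positive solutions. It is natural to ask whether the same hyperbola governs the time-dependent problem.

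To describe what is at stake, put
\[
\alpha=\frac{2(p+1)}{pq-1},\qquad \beta=\frac{2(q+1)}{pq-1},\qquad \sigma=\alpha+\beta .
\]
Then $\alpha\leq\beta$, $\alpha+2=p\beta$ and $\beta+2=q\alpha$. Condition \eqref{sub} reads $\sigma>N-2$, and the critical case is $\sigma=N-2$. For $z_0=(x_0,t_0)$ and $\ell>0$, the \emph{rescaling}
\begin{equation}\label{scale}
\hat u(x,t)=\ell^{\alpha}u(x_0+\ell x,t_0+\ell^2t),\qquad
\hat v(x,t)=\ell^{\beta}v(x_0+\ell x,t_0+\ell^2t)
\end{equation}
of a solution is again a solution. If a solution blows up at time $T$ faster than the spatially constant solution $\bigl(A(T-t)^{-\alpha/2},B(T-t)^{-\beta/2}\bigr)$, suitable rescalings converge to a nontrivial entire solution. A Liouville theorem for \eqref{P} therefore gives the blow-up rate, and also decay rates and a priori bounds \cite{PQS2}.

\subsection{Known Liouville theorems and blow-up estimates}

For the equation $w_t-\Delta w=w^p$, the Liouville theorem was proved by Bidaut-V\'eron \cite{BV} for $p<N(N+2)/(N-1)^2$. Quittner \cite{Quittner} reached the optimal range $(N-2)p<N+2$. His proof uses the decreasing weighted energy of Giga and Kohn \cite{GK}, and it extends to systems with gradient structure \cite{Quittner2}.

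System \eqref{P} is not a gradient flow. Its natural energy is indefinite, and formally
\begin{equation}\label{indef}
\frac{d}{dt}\int\Bigl(\nabla u\cdot\nabla v-\frac{u^{q+1}}{q+1}-\frac{v^{p+1}}{p+1}\Bigr)dx=-2\int u_tv_t\,dx ,
\end{equation}
which has no evident sign. Accordingly, much less is known. Escobedo and Herrero \cite{EH} proved that there is no global positive solution when $\beta\geq N$. This Fujita-type theorem gives the Liouville theorem and the type I blow-up rate in the same range \cite{AHV,CF,FS}. Outside that range, blow-up estimates have required extra hypotheses, such as monotonicity in time \cite{CM,Deng} or exponents close to each other \cite{Zaag}. We refer to \cite{QS} for an account. When $p=q$, bounded entire solutions satisfy $u=v$, and Quittner's theorem applies. To our knowledge, the optimal Liouville theorem for $p\neq q$ has been open in every dimension. The gap is large: the known range is $\beta\geq N$, and the expected one is $\alpha+\beta>N-2$.

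\subsection{Main results}

Here is our main theorem.

\begin{thm}\label{main}
Let $1\leq p\leq q$, $q>1$, and let \eqref{sub} hold. Assume that
\begin{equation}\label{hyp}
N\geq6\qquad\text{or}\qquad p\leq2 .
\end{equation}
Then $(0,0)$ is the only nonnegative classical solution of \eqref{P} in $\R^N\times\R$. If $p>1$, the same is true in $\R^N_+\times\R$ with zero Dirichlet boundary values.
\end{thm}

Positive steady states exist in $\R^N$ when \eqref{sub} fails. Hence, \emph{for $N\geq6$, system \eqref{P} has a nontrivial entire solution in $\R^N$ exactly when $(p,q)$ lies on or above the critical hyperbola.} In dimension three, the theorem covers all pairs with $p\leq2$.

To state the consequences, write $z=(x,t)$ and
\[
\mu=u^{1/\alpha}+v^{1/\beta},\qquad d(z,z')=\max\{|x-x'|,|t-t'|^{1/2}\}.
\]

\begin{thm}\label{universal}
Let $N,p,q$ be as in Theorem \ref{main}.

\textup{(1)} There is $C=C(N,p,q)$ such that every nonnegative classical solution of \eqref{P} in an open set $\mathcal O\subset\R^{N+1}$ satisfies
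\[
\mu(z)\leq \frac{C}{d(z,\partial\mathcal O)},\qquad z\in\mathcal O .
\]
In particular, if $\mathcal O=\R^N\times(0,T)$ with $0<T\leq\infty$, then
\[
u\leq C\bigl(t^{-\alpha/2}+(T-t)^{-\alpha/2}\bigr),\qquad
v\leq C\bigl(t^{-\beta/2}+(T-t)^{-\beta/2}\bigr).
\]

\textup{(2)} Let $p>1$ and let $\Omega$ be a smooth bounded domain. There is $C=C(p,q,\Omega)$ such that every nonnegative classical solution in $\Omega\times(0,T)$ with zero Dirichlet boundary values satisfies
\[
\mu\leq C\bigl(1+t^{-1/2}+(T-t)^{-1/2}\bigr).
\]
\end{thm}

Thus blow-up is always of type I, with a constant that does not depend on the solution.

On the hyperbola, the estimate in (1) is false, because \eqref{E} has a positive radial ground state $(U,V)$ with $U(0)=1$. The next theorem says that this is the only reason.

\begin{thm}\label{critical}
Let $N\geq3$, let $(p,q)$ be critical with $1\leq p\leq q$, and assume \eqref{hyp}. Let $(u_j,v_j)$ be nonnegative classical solutions of \eqref{P} in open sets $\mathcal O_j$. Suppose that $\mu_j(z_j)\,d(z_j,\partial\mathcal O_j)\to\infty$ for some $z_j\in\mathcal O_j$. Then, along a subsequence, suitable rescalings of $(u_j,v_j)$ converge to $(U,V)$ in $C^{2,1}_{\loc}(\R^{N+1})$.
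\end{thm}

This applies to every nontrivial entire solution in $\R^N$, and to every solution in $\R^N\times(0,T)$ whose blow-up is not of type I.

All three theorems come from the fact that \eqref{P} has a Lyapunov functional when $p\leq2$. On a bounded domain this takes the following form, with no restriction on $N$ or $q$.

\begin{thm}\label{lyap}
Let $1<p\leq2$, $q\geq p$, and let $\Omega$ be a smooth bounded domain. Let $(u,v)$ be a positive classical solution of \eqref{P} in $\Omega\times(0,T)$ with zero Dirichlet boundary values. Then
\[
\mathcal L(t)=\int_\Omega\Bigl(\nabla u\cdot\nabla v-\frac{u^{q+1}}{q+1}-\frac{v^{p+1}}{p+1}+\frac{u_t^2}{p\,v^{p-1}}\Bigr)dx
\]
is finite, and for $0<t_1<t_2<T$,
\begin{equation}\label{Lineq}
\mathcal L(t_2)+\frac{p-1}{p}\int_{t_1}^{t_2}\!\!\int_\Omega\frac{u^q}{v^p}\,u_t^2\,dx\,dt\leq\mathcal L(t_1).
\end{equation}
If $T=\infty$ and the solution is bounded for $t\geq1$, then its $C^2(\overline\Omega)$-distance from the set of steady states tends to zero.
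\end{thm}

For subcritical exponents the boundedness hypothesis is automatic, by Theorem \ref{universal}(2).

Our results leave open the case $N\leq5$, $2<p<q$, apart from the known range $\beta\geq N$. We also do not treat exponents below one.

\subsection{Outline of the proof}

If $N\geq6$ and $\sigma\geq N-2$, then $p\leq(N+2)/(N-2)\leq2$. So \eqref{hyp} always gives $p\leq2$.

The time derivative of the first equation is $(\partial_t-\Delta)u_t=pv^{p-1}v_t$. For $p\leq2$ the coefficient $pv^{p-1}$ is a concave nondecreasing function of $v$, so it is a supersolution of the heat equation. Picone's identity then yields
\[
(\partial_t-\Delta)\frac{u_t^2}{pv^{p-1}}\leq 2u_tv_t-\frac{p-1}{p}\,\frac{u^q}{v^p}\,u_t^2 .
\]
The term $2u_tv_t$ cancels the right-hand side of \eqref{indef} exactly, and a nonnegative \emph{dissipation} is left. For $p=1$ this is the usual energy identity for $(\partial_t-\Delta)^2u=u^q$.

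We have no analogue of the Giga--Kohn monotonicity formula, and we do not need one. Instead we compare two estimates for the dissipation in a large cylinder. The local energy inequality bounds it from above by terms of lower order. If no steady state arises as a limit, every point where the solution concentrates costs a definite amount of dissipation, which gives a lower bound. Together they yield a sublinear inequality, and iteration shows that the dissipation in a cylinder of radius $R$ is $O(R^{N-2-\sigma})$.

This scheme of a gap, a covering and a sublinear iteration is adapted from \cite[Section 5]{GHPY}, where it is applied to a symmetry defect. The idea of reducing to steady states through small dissipation comes from Quittner \cite{Quittner}.

Section 2 recalls the elliptic theorems and proves local estimates. Section 3 introduces the dissipation and proves Theorem \ref{lyap}. Section 4 contains the upper bound. Section 5 contains the lower bound, the iteration, and the proofs of Theorems \ref{main}--\ref{critical}.

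\section{Steady states and local estimates}

We use three results on \eqref{E}. The first two are recent preprints. They enter only in Section \ref{sec:final}.

\begin{thm}[OpenAI \cite{OpenAI}; see \cite{Souplet} for $N\leq4$]\label{TA}
If \eqref{sub} holds, then \eqref{E} has no positive classical solution in $\R^N$.
\end{thm}

\begin{thm}[Guo--Hu--Peng--Yuan {\cite[Theorem 1.1]{GHPY}}]\label{TB}
Let $N\geq3$ and let $(p,q)$ be critical. Every positive classical solution of \eqref{E} in $\R^N$ equals $\bigl(\lambda^\alpha U(\lambda(\cdot-a)),\lambda^\beta V(\lambda(\cdot-a))\bigr)$ for some $\lambda>0$ and $a\in\R^N$.
\end{thm}

\begin{thm}[Chen--Lin--Zou \cite{CLZ}; see also \cite{PQS1}]\label{TC}
Let $p,q>1$. Then \eqref{E} has no bounded positive classical solution in a half-space that vanishes on the boundary.
\end{thm}

For $N=1$, Theorems \ref{TA} and \ref{TC} are elementary consequences of concavity. By the strong maximum principle, a nontrivial nonnegative solution of \eqref{E} is positive.

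We write $\HH=\partial_t-\Delta$. Let $Q_\rho(z)$ be the open ball of the metric $d$, and let $Q_\rho=Q_\rho(0)$. Thus $|Q_\rho(z)|=|Q_1|\rho^{N+2}$. Unless stated otherwise, $\Omega$ is $\R^N$ or an open half-space. Solutions are nonnegative, vanish on $\partial\Omega$, and are extended by zero outside $\Omega$. A hat denotes a quantity computed for the rescaling \eqref{scale}. For instance, $\hat\mu(0)=\ell\mu(z_0)$.

\begin{lemma}\label{local}
Let $(u,v)$ be a solution in $Q_1\cap(\Omega\times\R)$ with $\mu\leq2$. There are $\nu\in(0,1)$ and $C$, depending only on $N,p,q$, such that $u,v,u_t,v_t$ have norm at most $C$ in $C^{2+\nu,1+\nu/2}\bigl(Q_{1/2}\cap(\overline\Omega\times\R)\bigr)$. If $0\in\Omega$, then at the origin
\begin{equation}\label{landau}
v_t^2\leq Cv,\qquad u_t^2\leq Cv^{1/(q+2)} .
\end{equation}
\end{lemma}

\begin{proof}
The right-hand sides of \eqref{P} are bounded, and the powers are locally Lipschitz. Interior and boundary $L^s$ estimates, followed by Schauder estimates \cite{LSU}, bound $u$ and $v$ in $C^{2+\nu,1+\nu/2}$ on $Q_{3/4}\cap(\overline\Omega\times\R)$. Let $\phi,\psi$ be difference quotients of $u,v$ in time, with step $h$. They vanish on $\partial\Omega$, and
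\[
\HH\phi=a\psi,\qquad a=p\int_0^1\bigl(\theta v(\cdot,t+h)+(1-\theta)v(\cdot,t)\bigr)^{p-1}d\theta .
\]
For small $\nu$, both $a$ and $\psi$ are bounded in $C^{\nu,\nu/2}$, uniformly in $h$. Schauder estimates give the bound for $u_t$, and the same argument applies to $v_t$.

Let $C_1$ bound $|v_t|$ and $|v_{tt}|$ in $Q_{1/2}$. For $|s|<1/4$,
\[
0\leq v(0,s)\leq v(0)+sv_t(0)+C_1s^2/2 .
\]
The choice $s=-v_t(0)/(8C_1)$ gives $v_t(0)^2\leq Cv(0)$. Likewise $u_t(0)^2\leq Cu(0)$.

It remains to show that $b^{q+2}\leq Cv(0)$, where $b=u(0)$. We may assume $b>0$. The extension of $u$ by zero is Lipschitz for $d$ in $Q_{1/2}$. Hence $u\geq b/2$ in $Q_\rho$ with $\rho=cb<1/2$, and in particular $Q_\rho\subset\Omega\times\R$. The function
\[
w=\frac{(b/2)^q}{2N+1}\,(t+\rho^2-|x|^2)
\]
satisfies $\HH w\leq\HH v$ in $B_\rho\times(-\rho^2,0]$, and $w\leq0$ on the parabolic boundary. Therefore $v(0)\geq w(0)=c'b^{q+2}$.
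\end{proof}

The H\"older estimates also hold near the boundary of a smooth bounded domain, uniformly under magnification. We use them in the following way. Suppose that $(u_j,v_j)$ are solutions with $\mu_j(0)=1$ and $\mu_j\leq2$ in $Q_j$. Then a subsequence converges to a nontrivial bounded entire solution in $\R^N$ or in a half-space. The convergence is locally uniform. Inside the limit domain, the functions and their time derivatives converge in $C^{2,1}_{\loc}$.

Such sequences are produced by the doubling lemma of Pol\'a\v cik, Quittner and Souplet \cite{PQS1}. We include the proof of the version needed here.

\begin{lemma}\label{doubling}
Let $L>0$ and $\mu(z_0)>0$, and let $\mu\geq0$ be continuous on the closure of $Q_{2L/\mu(z_0)}(z_0)$. Then there is a point $z_*$ such that
\[
\mu(z_*)\geq\mu(z_0),\qquad Q_{L/\mu(z_*)}(z_*)\subset Q_{2L/\mu(z_0)}(z_0),\qquad
\mu\leq2\mu(z_*)\ \text{ in }Q_{L/\mu(z_*)}(z_*).
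\]
\end{lemma}

\begin{proof}
As long as it is possible, choose $z_{i+1}\in Q_{L/\mu(z_i)}(z_i)$ with $\mu(z_{i+1})>2\mu(z_i)$. Since $\mu(z_i)\geq2^i\mu(z_0)$, all these cylinders lie in $Q_{2L/\mu(z_0)}(z_0)$. There $\mu$ is bounded, so the process stops. Its last point is $z_*$.
\end{proof}

\section{A nonnegative dissipation}

From now on $1\leq p\leq2$. To avoid dividing by $v$ where it is small, we fix $\eps>0$ and set
\[
e=\nabla u\cdot\nabla v-\frac{u^{q+1}}{q+1}-\frac{v^{p+1}}{p+1},\qquad
k_\eps=\frac{u_t^2}{p(v+\eps)^{p-1}} .
\]
The dissipation is
\[
D_\eps=
\begin{cases}
\dfrac{p-1}{p}\,\dfrac{u^q\,u_t^2}{(v+\eps)^p}, & 1<p\leq2,\\[2ex]
2|\nabla u_t|^2, & p=1 .
\end{cases}
\]
It is nonincreasing in $\eps$. We denote its limit as $\eps\downarrow0$ by $D_0$. All these quantities are set equal to zero outside $\Omega$. Under the rescaling \eqref{scale}, with $\hat\eps=\ell^\beta\eps$, we have at corresponding points
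\begin{equation}\label{homog}
\hat e=\ell^{\sigma+2}e,\qquad \hat k_{\hat\eps}=\ell^{\sigma+2}k_\eps,\qquad \hat D_{\hat\eps}=\ell^{\sigma+4}D_\eps .
\end{equation}

\begin{prop}\label{key}
Every nonnegative classical solution of \eqref{P} satisfies
\begin{equation}\label{keyineq}
\partial_t(e+k_\eps)-\dv\bigl(u_t\nabla v+v_t\nabla u+\nabla k_\eps\bigr)+D_\eps\leq\frac{2\eps}{v+\eps}\,|u_tv_t| .
\end{equation}
The vector field under the divergence vanishes on a smooth boundary where $u=v=0$.
\end{prop}

\begin{proof}
The regularity needed below is given by Lemma \ref{local}. By \eqref{P},
\begin{equation}\label{energy}
e_t-\dv(u_t\nabla v+v_t\nabla u)=-u_t(\Delta v+u^q)-v_t(\Delta u+v^p)=-2u_tv_t .
\end{equation}
For functions $\phi$ and $M>0$ of class $C^{2,1}$, Picone's identity reads
\begin{equation}\label{picone}
\HH\Bigl(\frac{\phi^2}{M}\Bigr)=\frac{2\phi}{M}\,\HH\phi-\frac{\phi^2}{M^2}\,\HH M-2M\Bigl|\nabla\frac{\phi}{M}\Bigr|^2 .
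\end{equation}
Take $\phi=u_t$ and $M=p(v+\eps)^{p-1}$. Then $\HH\phi=pv^{p-1}v_t$, and
\[
\HH M=p(p-1)(v+\eps)^{p-2}u^q+p(p-1)(2-p)(v+\eps)^{p-3}|\nabla v|^2 .
\]
The last term is nonnegative because $1\leq p\leq2$. If $p>1$, we discard it together with the gradient term in \eqref{picone}. If $p=1$, then $M=1$ and we keep the gradient term in \eqref{picone}. In both cases
\[
\HH k_\eps\leq2\chi\,u_tv_t-D_\eps,\qquad \chi=\Bigl(\frac{v}{v+\eps}\Bigr)^{p-1},
\]
with $\chi=1$ when $p=1$. Adding \eqref{energy} proves \eqref{keyineq}, since $0\leq1-\chi\leq\eps/(v+\eps)$.

On the boundary we have $u_t=v_t=0$, and therefore also $\nabla k_\eps=0$.
\end{proof}

The dissipation vanishes only on steady states.

\begin{lemma}\label{zero}
A bounded entire solution with $D_1\equiv0$ is independent of $t$.
\end{lemma}

\begin{proof}
It suffices to prove that $u_t\equiv0$, because then $v^p=-\Delta u$. If $p>1$, then $u^qu_t^2=0$ gives $\partial_t(u^{1+q/2})=0$, and we are done.

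Let $p=1$. Then $u_t=a(t)$, and the differentiated equations give $v_t=a'(t)$ and $qu^{q-1}a(t)=a''(t)$. Suppose that $a(t_0)\neq0$. Since $q>1$, the function $u(\cdot,t_0)$ is constant. As $u_t$ does not depend on $x$, neither does $u$. Hence $v=u_t$ and $u_{tt}=u^q\geq0$. A bounded convex function on $\R$ is constant, which contradicts $a(t_0)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lyap}]
On compact time intervals, Hopf's lemma gives $v\geq c\operatorname{dist}(x,\partial\Omega)$, and boundary regularity gives $|u_t|\leq C\operatorname{dist}(x,\partial\Omega)$. So $\mathcal L$ is finite. Integrate \eqref{keyineq} over $\Omega\times(t_1,t_2)$, and let $\eps\downarrow0$. The right-hand side tends to zero by dominated convergence, and the terms with $k_\eps$ and $D_\eps$ converge by monotone convergence. This gives \eqref{Lineq}.

Let the solution be bounded for $t\geq1$. Then $\mathcal L\geq\int_\Omega e\geq-C$ for $t\geq2$, so $\int_2^\infty\!\int_\Omega u^qu_t^2<\infty$. For any $t_j\to\infty$, a subsequence of the translates $(u,v)(\cdot,t_j+\cdot)$ converges in $C^{2,1}(\overline\Omega\times[-1,1])$. The limit is a solution with $u^qu_t^2=0$, hence a steady state.
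\end{proof}

\section{Estimate of the dissipation}

In this section $(u,v)$ is a nontrivial entire solution in $\Omega$ with $\mu\leq1$. For $z\in\R^{N+1}$ we define the regularity scale
\[
r(z)=\sup\{\rho>0:\ \mu\leq1/\rho\ \text{ in }Q_\rho(z)\}.
\]
Then $1\leq r<\infty$, the function $r$ is $1$-Lipschitz for $d$, and $\mu\leq1/r(z)$ in $Q_{r(z)}(z)$. Put
\[
\kappa=\min\Bigl\{1,\frac{\beta}{q+2}\Bigr\},\qquad \gamma=\sigma+4-\kappa,\qquad
F(R)=\frac1{|Q_R|}\int_{Q_R}\max\Bigl\{1,\frac R{r(z)}\Bigr\}^{\gamma}dz .
\]
Since $r\geq1$,
\begin{equation}\label{Fpoly}
1\leq F(R)\leq R^\gamma\qquad\text{for }R\geq1 .
\end{equation}

At scale $R$ we choose $\eps=R^{-\beta}$. The error terms that arise from localizing \eqref{keyineq} are collected in
\[
W_R=\frac{|e|+k_\eps}{R^2}+\frac{|u_t||\nabla v|+|v_t||\nabla u|}{R}+\frac{\eps}{v+\eps}\,|u_tv_t|,\qquad \eps=R^{-\beta}.
\]
By \eqref{homog}, the dissipation has degree $\sigma+4$. The next proposition bounds the errors by the strictly smaller power $\gamma$ of $1/r$.

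\begin{prop}\label{upper}
There is $C=C(N,p,q)$ such that for every $R>0$,
\begin{gather}
\int_{Q_{2R}}D_{R^{-\beta}}\leq C\int_{Q_{4R}}W_R,\label{U1}\\
W_R(z)\leq CR^{-\sigma-4}\max\{1,R/r(z)\}^{\gamma}.\label{U2}
\end{gather}
Consequently,
\begin{equation}\label{U3}
\int_{Q_{2R}}D_{R^{-\beta}}\leq CR^{N-2-\sigma}F(4R).
\end{equation}
\end{prop}

\begin{proof}
Choose $\eta\in C_c^\infty(Q_{4R})$ with $0\leq\eta\leq1$, $\eta=1$ in $Q_{2R}$, and
\[
|\eta_t|+|\Delta\eta|+|\nabla\eta|^2\leq CR^{-2}.
\]
Multiply \eqref{keyineq} by $\eta$ and integrate by parts over $\Omega\times\R$. No boundary terms appear, because $k_\eps$ and the vector field in \eqref{keyineq} vanish on $\partial\Omega$. We obtain
\[
\int\eta D_\eps\leq\int\Bigl(\eta_t(e+k_\eps)+k_\eps\Delta\eta-\nabla\eta\cdot(u_t\nabla v+v_t\nabla u)+\frac{2\eps\eta}{v+\eps}|u_tv_t|\Bigr).
\]
This proves \eqref{U1}.

Fix $z\in\Omega\times\R$, and let $\ell=\min\{r(z),R\}$ and $s=\ell/R\leq1$. The rescaling at $z$ with factor $\ell$ satisfies $\hat\mu\leq1$ in $Q_1$, and $\hat\eps=s^\beta$. By \eqref{homog},
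\[
\ell^{\sigma+4}W_R(z)=s^2\bigl(|\hat e|+\hat k_{\hat\eps}\bigr)+s\bigl(|\hat u_t||\nabla\hat v|+|\hat v_t||\nabla\hat u|\bigr)+\frac{\hat\eps}{\hat v+\hat\eps}\,|\hat u_t\hat v_t| ,
\]
where the right-hand side is evaluated at the origin. By Lemma \ref{local}, $\hat e$ and the first derivatives of $\hat u,\hat v$ are bounded. The first inequality in \eqref{landau} gives
\[
\frac{\hat\eps}{\hat v+\hat\eps}\,|\hat u_t\hat v_t|\leq C\,\frac{\hat\eps\,\hat v^{1/2}}{\hat v+\hat\eps}\leq C\hat\eps^{1/2}=Cs^{\beta/2}.
\]
Next, note that $s^\beta\leq\hat v+\hat\eps\leq2$ and $\beta(p-1)=2+\alpha-\beta\leq2$. The second inequality in \eqref{landau} therefore gives
\[
s^2\hat k_{\hat\eps}\leq Cs^2(\hat v+\hat\eps)^{\frac1{q+2}-(p-1)}\leq C\max\bigl\{s^2,\ s^{\beta/(q+2)}\bigr\}.
\]
Altogether $W_R(z)\leq C\ell^{-\sigma-4}s^\kappa=CR^{-\sigma-4}s^{-\gamma}$, which is \eqref{U2}. Integrating it over $Q_{4R}$ and using \eqref{U1} gives \eqref{U3}.
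\end{proof}

\section{Proofs of Theorems \ref{main}--\ref{critical}}

\subsection{Reduction to steady states}

The following result is independent of Theorems \ref{TA}--\ref{TC}.

\begin{thm}\label{reduction}
Let $1\leq p\leq2$, $p\leq q$, $q>1$ and $\sigma\geq N-2$. Let $(u,v)$ be a nontrivial bounded entire solution in $\Omega$. Then some sequence of its rescalings converges locally uniformly to a nontrivial bounded steady state in $\R^N$ or in a half-space. If $\Omega=\R^N$, the limit is a steady state in $\R^N$.
\end{thm}

After a rescaling, we may assume that $\mu\leq1$, and that $0\in\partial\Omega$ if $\Omega$ is a half-space. We argue by contradiction. Until the end of the proof we suppose that
\begin{equation}\label{nosteady}
\text{no sequence of rescalings of $(u,v)$ converges to a nontrivial bounded steady state.}
\end{equation}
Constants may now depend on $(u,v)$. We first show that \eqref{nosteady} forces a definite amount of dissipation near every point, at its regularity scale.

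\begin{lemma}\label{gap}
There are $L\geq1$ and $\delta>0$ such that
\begin{equation}\label{lower}
\int_{Q_{3Ls}(z)}D_{R^{-\beta}}\geq\delta s^{N-2-\sigma}\qquad\text{whenever }r(z)<s\leq R .
\end{equation}
\end{lemma}

\begin{proof}
We claim that, for suitable $L\geq1$ and $\delta>0$, every rescaling of $(u,v)$ with $\hat\mu(0)=1$ and $\hat\mu\leq2$ in $Q_L$ satisfies
\begin{equation}\label{gapclaim}
\int_{Q_L}\hat D_1\geq\delta .
\end{equation}
Otherwise \eqref{gapclaim} fails for $L=j$, $\delta=1/j$ and a sequence of such rescalings. By Lemma \ref{local}, a subsequence converges to a nontrivial bounded entire solution with $D_1\equiv0$. By Lemma \ref{zero} it is a steady state, contrary to \eqref{nosteady}.

Now let $r(z)<s\leq R$. By the definition of $r$, there is $z_0\in Q_s(z)$ with $\mu(z_0)>1/s$. Let $z_*$ be given by Lemma \ref{doubling}, and let $\ell=1/\mu(z_*)$. Then $\ell<s$ and
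\[
Q_{L\ell}(z_*)\subset Q_{2Ls}(z_0)\subset Q_{3Ls}(z).
\]
The rescaling at $z_*$ with factor $\ell$ satisfies \eqref{gapclaim}, and $\hat\eps=(\ell/R)^\beta\leq1$. By \eqref{homog},
\[
\int_{Q_{L\ell}(z_*)}D_{R^{-\beta}}=\ell^{N-2-\sigma}\int_{Q_L}\hat D_{\hat\eps}\geq\delta\ell^{N-2-\sigma}\geq\delta s^{N-2-\sigma}.
\]
The last step uses $\sigma\geq N-2$.
\end{proof}

Comparing this lower bound with Proposition \ref{upper} controls $F$.

\begin{lemma}\label{iteration}
The function $F$ is bounded on $[1,\infty)$.
\end{lemma}

\begin{proof}
For $0<s\leq R$, let $S_s=\{z\in Q_R: r(z)<s\}$. Suppose first that $3Ls\leq R$. Then $Q_{3Ls}(z)\subset Q_{2R}$ for $z\in S_s$. Integrate \eqref{lower} over $S_s$, and apply Fubini's theorem and \eqref{U3}. This gives
\[
\delta s^{N-2-\sigma}|S_s|\leq|Q_{3Ls}|\int_{Q_{2R}}D_{R^{-\beta}}\leq Cs^{N+2}R^{N-2-\sigma}F(4R).
\]
Hence
\begin{equation}\label{weak}
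\frac{|S_s|}{|Q_R|}\leq C\Bigl(\frac sR\Bigr)^{\sigma+4}F(4R).
\end{equation}
Since $F\geq1$, this also holds for $R/(3L)<s\leq R$, with a larger $C$.

For any $\Lambda\geq1$, the layer-cake formula and \eqref{weak} give
\[
F(R)=1+\gamma\int_1^\infty\lambda^{\gamma-1}\frac{|S_{R/\lambda}|}{|Q_R|}\,d\lambda
\leq\Lambda^\gamma+CF(4R)\int_\Lambda^\infty\lambda^{-1-\kappa}\,d\lambda .
\]
Choosing $\Lambda=F(4R)^{1/(\sigma+4)}$, we find $C_0\geq1$ such that
\[
F(R)\leq C_0F(4R)^\vartheta,\qquad \vartheta=\frac{\gamma}{\sigma+4}<1 .
\]
We iterate this $j$ times and use \eqref{Fpoly}. For $R\geq1$,
\[
\log F(R)\leq\frac{\log C_0}{1-\vartheta}+\vartheta^j\gamma\log(4^jR).
\]
The last term tends to zero as $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
By Lemma \ref{iteration} and \eqref{U3},
\begin{equation}\label{growth}
\int_{Q_{2R}}D_{R^{-\beta}}\leq CR^{N-2-\sigma},\qquad R\geq1 .
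\end{equation}
As $R\to\infty$, the left-hand side increases to $\int_{\R^{N+1}}D_0$. This integral is positive, by Lemma \ref{gap} and the finiteness of $r$. If $\sigma>N-2$, this already contradicts \eqref{growth}.

Let $\sigma=N-2$. Then \eqref{growth} shows that $D_0$ is integrable, and we will prove that its integral is zero. Choose $R_0$ with $\int_{\R^{N+1}\setminus Q_{R_0}}D_0<\delta$. By \eqref{lower}, the cylinder $Q_{3Ls}(z)$ meets $Q_{R_0}$ whenever $s>r(z)$. Since $r\geq1$, it follows that
\begin{equation}\label{rlinear}
d(z,0)\leq R_0+3Lr(z)\leq Cr(z)\qquad\text{for all }z .
\end{equation}

Let $(u_R,v_R)$ be the rescaling at the origin with factor $R$. It is a solution in the same domain $\Omega$. By \eqref{rlinear}, it satisfies $\mu_R\leq C/d(z,0)$. By Lemma \ref{local}, the family is precompact away from the origin, and every limit $(\bar u,\bar v)$ as $R\to\infty$ is a solution there with
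\[
\bar u\leq Cd(z,0)^{-\alpha},\qquad |\bar u_t|\leq Cd(z,0)^{-\alpha-2}.
\]
Since $\sigma+4=N+2$, the integral of the dissipation is invariant under rescaling. So for $\rho>0$, the integral of $D_1[u_R,v_R]$ outside $Q_\rho$ is at most $\int_{\R^{N+1}\setminus Q_{\rho R}}D_0$, which tends to zero. Thus $D_1[\bar u,\bar v]=0$ away from the origin.

If $p>1$, this gives $\bar u_t=0$ for $x\neq0$. If $p=1$, then $\bar u_t(\cdot,t)$ is constant for $t\neq0$, and the constant is zero because $\bar u_t$ decays as $|x|\to\infty$. In both cases the decay of $\bar u$ as $|t|\to\infty$ yields $\bar u=0$, and then $\bar v^p=\HH\bar u=0$. Therefore $(u_R,v_R)\to(0,0)$ in $C^{2,1}_{\loc}$ in $(\Omega\times\R)\setminus\{0\}$.

Finally, \eqref{U1} and scaling give
\[
\int_{Q_{2R}}D_{R^{-\beta}}\leq C\int_{Q_4}W_1[u_R,v_R].
\]
The integrand on the right tends to zero almost everywhere. By \eqref{U2} and \eqref{rlinear}, it is at most $C\bigl(1+d(z,0)^{-\gamma}\bigr)$. This function is integrable on $Q_4$, because $\gamma<N+2$. Dominated convergence gives $\int_{\R^{N+1}}D_0=0$, a contradiction. Hence \eqref{nosteady} is false.
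\end{proof}

\subsection{Conclusion}\label{sec:final}

Recall that $p\leq2$ under the hypotheses of Theorems \ref{main}--\ref{critical}.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that there is a nontrivial entire solution in $\Omega$, and fix $z_0$ with $\mu(z_0)>0$. Apply Lemma \ref{doubling} with $L=j$, and rescale at the resulting point $z_*$ with factor $1/\mu(z_*)$. A subsequence converges to a nontrivial \emph{bounded} entire solution. Theorem \ref{reduction} then provides a nontrivial bounded steady state.

If $\Omega=\R^N$, this steady state is defined in $\R^N$, which contradicts Theorem \ref{TA}. If $\Omega$ is a half-space and $p>1$, it contradicts Theorem \ref{TA} or Theorem \ref{TC}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
If (1) fails, there are solutions in open sets $\mathcal O_j$ and points $z_j$ with $\mu_j(z_j)\,d(z_j,\partial\mathcal O_j)>2j$. Lemma \ref{doubling} with $L=j$ gives rescalings that are defined in $Q_j$ and satisfy $\hat\mu_j(0)=1$ and $\hat\mu_j\leq2$ there. A subsequence converges to a nontrivial entire solution in $\R^N$, contrary to Theorem \ref{main}.

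If (2) fails, there are solutions in $\Omega\times(0,T_j)$ and points $z_j=(x_j,t_j)$ with
\[
\mu_j(z_j)>2j\bigl(1+t_j^{-1/2}+(T_j-t_j)^{-1/2}\bigr).
\]
Extend $\mu_j$ by zero to $\R^N\times(0,T_j)$, and apply Lemma \ref{doubling} with $L=j$. The scaling factors are at most $1/(2j)$. So, along a subsequence, the rescaled domains converge to $\R^N$ or to a half-space. The rescaled solutions converge to a nontrivial entire solution there, again contrary to Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{critical}]
As in the proof of Theorem \ref{universal}(1), rescalings of a subsequence of $(u_j,v_j)$ converge to a nontrivial bounded entire solution $(u,v)$ in $\R^N$. By Theorem \ref{reduction}, rescalings of $(u,v)$ converge to a positive solution of \eqref{E} in $\R^N$. By Theorem \ref{TB}, one further fixed rescaling turns this limit into $(U,V)$. A composition of rescalings is a rescaling, so a diagonal argument gives rescalings of a subsequence of $(u_j,v_j)$ that converge locally uniformly to $(U,V)$. By Lemma \ref{local}, the convergence holds in $C^{2,1}_{\loc}(\R^{N+1})$.
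\end{proof}

\end{document}
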